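\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\g}{\mathfrak g}
\newcommand{\M}{\mathcal M}
\newcommand{\Sv}{\mathcal S}
\newcommand{\1}{\mathbf 1}
\newcommand{\Fin}{F_{\mathrm{in}}}

\begin{document}

\title[A Scale-Critical Concentration Criterion]{A Scale-Critical Concentration Criterion for Large-Data Hard-Sphere Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

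\begin{abstract}
We prove that a solution of the three-dimensional hard-sphere Boltzmann equation stays bounded as long as the mass, energy and entropy contained in a ball of radius $r$ are at most of order $r^2$. No smallness is assumed, and the exponent $2$ is the one fixed by the scaling of the equation. The condition allows unbounded macroscopic densities, which may lie in $L^3$ or concentrate near surfaces. The result holds on the torus and in smooth domains with inflow boundary data. It gives weighted $L^\infty$ bounds that are uniform in time and, on the torus, exponential convergence to equilibrium.

For flows invariant under a group with two-dimensional orbits, the criterion follows from the H-theorem. We thus obtain unconditional global well-posedness, for symmetric data of any size, between concentric spheres, coaxial cylinders and parallel plates.

The proof sorts particles by the time elapsed since their last collision. Young particles cannot form a concentration, because the gas is optically thin over a long range of small scales. Old particles can, but they collide too rarely to reproduce it.
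\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study a rarefied gas of hard spheres, whose density $F(t,x,v)\ge0$ obeys the Boltzmann equation
\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=Q_+(F,F)-L(F)F,\qquad x\in\Omega,\quad v\in\R^3 .
\end{equation}
The gain operator and the collision frequency are
\[
Q_+(f,g)(v)=\frac1{4\pi}\int_{\R^3}\!\int_{\Sp^2}|v-v_*|f(v')g(v_*')\,d\sigma\,dv_*,
\qquad
L(f)(v)=\int_{\R^3}|v-u|f(u)\,du,
\]
where $v',v'_*=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. The domain $\Omega$ is an open subset, with smooth and possibly empty boundary, of a cubic flat torus $\T^3$ of any size. This includes the torus itself, slabs and cylindrical shells. It also includes every smooth bounded domain of $\R^3$, and in that case we call $\Omega$ \emph{bounded}. With $n$ the outer normal, we prescribe
\begin{equation}\label{BC}
F|_{t=0}=F_0,\qquad F=\Fin\quad\text{on }\gamma_-=\{(x,v):x\in\partial\Omega,\ v\cdot n(x)\le0\}.
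\end{equation}

Collisions conserve mass, momentum and energy. Let $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\Psi(F)=F\log(F/\mu)-F+\mu$. The H-theorem reads
\begin{equation}\label{H}
\iint_{\Omega\times\R^3}\Psi(F(t))\,dx\,dv\le\iint_{\Omega\times\R^3}\Psi(F_0)\,dx\,dv+\int_0^t\!\!\iint_{\gamma_-}\Psi(\Fin)\,|v\cdot n| .
\end{equation}
With $\jb v=(1+|v|^2)^{1/2}$, the left side controls the $L^1_x$ norm of
\begin{equation}\label{defh}
h(t,x)=\int_{\R^3}\big(\jb v^2+\log_+F\big)F\,dv,
\end{equation}
which gathers the local mass, energy and entropy. For general large data this is essentially all that is known a priori.

DiPerna and Lions \cite{DL} built global renormalized solutions from this information. Bounded global solutions are known near equilibrium \cite{Ukai,Guo}, near vacuum \cite{IS84}, and for large amplitudes when an integral norm of the perturbation is small \cite{DW}. Whether bounded data always produce bounded solutions is open. Recent preprints report blow-up for kernels growing faster than the hard-sphere one \cite{JSWZZ} and nonuniqueness for rough hard-sphere data \cite{OAI}.

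It is therefore natural to ask which macroscopic information excludes a singularity. Desvillettes and Villani \cite{DV} deduced relaxation to equilibrium from uniform smoothness and positivity. Without angular cutoff, Imbert and Silvestre \cite{IS} obtained regularity from pointwise bounds on the mass, energy and entropy densities; see \cite{GHS} for a pointwise criterion of another kind. For cutoff hard potentials on the torus, He, Jiang, Kim, Lee and Park \cite{HJKLP} proved uniform bounds and exponential convergence under the condition
\begin{equation}\label{old}
\sup_{t\ge0}\int_{\R^3}W(v)\sup_{x}F(t,x,v)\,dv<\infty
\end{equation}
for suitable weights $W$, and they proposed domains with boundary as a further goal. Lee \cite{Lee} made the relaxation of bounded solutions constructive. Each of these hypotheses bounds the density at every point.

Much more is known in one space dimension. After work on truncated kernels \cite{BCP,Wynter}, Zhu \cite{Zhu} proved global well-posedness for hard spheres on the line and on the circle with no condition on the size of the data. His proof uses interaction functionals that are specific to one dimension.

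The two lines of work are linked by scaling. Equation \eqref{BE} is invariant under $F\mapsto\lambda F(\lambda t,\lambda x,v)$, and so is the supremum over all balls of
\[
\frac1{r^2}\int_{B_r(x)}\int_{\R^3}F\,dv\,dy .
\]
This number is the mean optical depth of the ball. Under \eqref{old} it is $O(r)$, a full power better than the scaling requires. For a flow depending on one variable it is bounded by the total mass. We show that a bound at this critical order, with the logarithmic gain supplied by the entropy, suffices in three dimensions.

\subsection{Main results}

We regard functions on $\T^3$ as periodic functions on $\R^3$, and we extend $F$ by zero for $t<0$ and for $x\notin\Omega$. We write $\|f\|_{\infty,p}=\sup\jb v^p|f|$, $\nu=L(F)$ and $Q_+=Q_+(F,F)$.

Given $(t,x,v)$, let $t_b$ be the supremum of those $s\le t$ for which the segment from $x$ to $x-sv$ lies in $\Omega$. Let $F^\flat$ be the value of the datum, $\Fin$ or $F_0$, at $(t-t_b,x-t_bv,v)$. The probability of flying for a time $s$ without collision is
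\[
\Sv(s)=\1_{\{s\le t_b\}}\exp\Big(-\int_0^s\nu(t-s',x-s'v,v)\,ds'\Big).
\]

\begin{definition}
A \emph{mild solution} on $[0,T]$ is a nonnegative Borel function $F$ such that $\sup_{t\le T}\|F(t)\|_{\infty,p}<\infty$ and, at every point,
\begin{equation}\label{mild}
F(t,x,v)=\Sv(t_b)F^\flat+\int_0^\infty\Sv(s)\,Q_+(t-s,x-sv,v)\,ds .
\end{equation}
\end{definition}

Throughout, $p>7$, and the data are nonnegative Borel functions with
\begin{equation}\label{data}
\|F_0\|_{\infty,p}+\sup_{t\ge0}\|\Fin(t)\|_{\infty,p}\le M_0<\infty .
\end{equation}
By Proposition \ref{local} there is a unique maximal mild solution, defined on an interval $[0,T^*)$. If $T^*<\infty$, then $\|F(t)\|_{\infty,p}$ is unbounded on this interval. We say that the data are \emph{nondegenerate} in the following two cases:
\begin{itemize}
\item $\Omega=\T^3$ and $F_0$ has positive mass;
\item $\partial\Omega\ne\emptyset$ and $\Fin\ge\varphi(v)$ for some continuous $\varphi>0$.
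\end{itemize}
In both cases $F_0$ may contain vacuum.

\begin{theorem}\label{main}
Let the data satisfy \eqref{data} and be nondegenerate. Suppose that, for some $A<\infty$,
\begin{equation}\label{crit}
\int_{B_r(x)}\int_{\R^3}\Big(|v|^2+\log\frac er\Big)F(t,y,v)\,dv\,dy\le Ar^2
\end{equation}
for all $t<T^*$, $x\in\R^3$ and $0<r\le1$. Then
\[
T^*=\infty\qquad\text{and}\qquad\sup_{t\ge0}\|F(t)\|_{\infty,p}<\infty .
\]
If $\Omega$ is bounded, the conclusion $T^*=\infty$ holds without nondegeneracy.

Suppose in addition that $\Omega$ is the unit torus, that $F_0$ has the mass, momentum and energy of $\mu$, and that $p$ is larger than an absolute constant. Then $F$ is the only global dissipative mild solution with datum $F_0$ in the sense of \cite{HJKLP}, and for some $C_F,\lambda_\infty>0$,
\begin{equation}\label{decay}
\|\jb v^p(F(t)-\mu)\|_{L^\infty_{x,v}}\le C_Fe^{-\lambda_\infty t}.
\end{equation}
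\end{theorem}

The logarithm in \eqref{crit} is provided by the entropy.

\begin{corollary}\label{cor}
In Theorem \ref{main}, condition \eqref{crit} may be replaced by
\begin{equation}\label{morrey}
\sup_{t<T^*}\ \sup_{x,\ r\le1}\ \frac1{r^2}\int_{B_r(x)}h(t,y)\,dy<\infty ,
\end{equation}
with $h$ defined by \eqref{defh}. In particular, it suffices that $h$ be bounded in $L^3(\Omega)$, or in $L^{3,\infty}(\Omega)$.
\end{corollary}

We next turn to flows for which \eqref{morrey} holds automatically. Rotations act on $x$ and $v$ simultaneously.

\begin{theorem}\label{sym}
Let $0<R_1<R_2$, let the data satisfy \eqref{data}, and consider one of the following settings.
\begin{enumerate}
\item[(i)] $\Omega=\{R_1<|x|<R_2\}$, and the data are invariant under rotations.
\item[(ii)] $\Omega=\{R_1^2<x_1^2+x_2^2<R_2^2\}$, and the data are nondegenerate and invariant under rotations about the $x_3$-axis and translations along it.
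\item[(iii)] $\Omega=\{R_1<x_1<R_2\}$, and the data are nondegenerate and independent of $x_2,x_3$.
\end{enumerate}
Then \eqref{BE}--\eqref{BC} has a unique global mild solution. If $\Fin=\mu$, then $\sup_{t\ge0}\|F(t)\|_{\infty,p}<\infty$.

If instead $\Omega$ is a ball centered at the origin and the data are invariant under rotations, then $T^*<\infty$ is possible only if $r^{-2}\int_{|y|<r}h(t,y)\,dy$ is unbounded for $t<T^*$, $r>0$.
\end{theorem}

\begin{remark}
Condition \eqref{old} with $W\ge\jb v^2$ implies \eqref{crit}, with a factor $r\log(e/r)$ to spare. Unlike \eqref{old}, condition \eqref{morrey} allows $h$ to behave like $|x-x_0|^{-1}$, or to approach a surface measure.
\end{remark}

\begin{remark}
If a solution on the torus depends on $d$ of the space variables, \eqref{morrey} follows from a bound on $h$ in $L^d(\T^d)$. For $d=1$ this bound is \eqref{H}. Thus we recover the periodic case of Zhu's global existence theorem \cite{Zhu}, for $p>7$ instead of $p>6$, by a different proof. To our knowledge, Theorem \ref{sym} is the first large-data well-posedness result for hard spheres in curved geometry. In case (ii) the gas may swirl and move along the axis, and in all cases the inflow may depend on time and be far from equilibrium.
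\end{remark}

\begin{remark}
We do not prove that \eqref{crit} holds for general three-dimensional data, and we do not treat kernels $|v-v_*|^\gamma$ with $\gamma<1$. In a bounded domain, the finite-time estimate uses only an upper bound for the incoming trace. It therefore applies to diffuse reflection as long as the mass flux to the wall stays bounded, but we do not know how to derive such a flux bound from \eqref{crit}.
\end{remark}

\subsection{Proof Strategy and Main Ideas}

As in \cite{HJKLP}, we first bound the collision frequency from below and then bound $F$ from above. Here neither step can start from a pointwise bound on the density. Both rest on the change of variables $v\mapsto x-sv$, used since Vidav \cite{Vidav} and Guo \cite{Guo}, which turns \eqref{crit} into a bound on the optical depth of a typical ray. Let $N$ be the weighted supremum of $F$.

\subsubsection{A weak lower bound.}
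A typical ray of bounded length has optical depth $O(\sqrt{\log N})$. This gives $\nu\ge\jb v/D$ with $D=N^{o(1)}$. It then suffices to prove a bound $N\le CD^C$.

\subsubsection{Large velocities.}
Collisions of a fast particle with slow ones are absorbed by the loss term. The energy part of \eqref{crit} shows that collisions between fast particles matter only on a sparse set of rays. An $L^p$-improving estimate for the gain term makes this set harmless, and $N$ is bounded by a power of $D\sup F$.

\subsubsection{Young and old particles.}
It remains to bound $\sup F$, and this problem is critical. The optical depth is small at each dyadic distance, but its sum over all distances is not. Moreover, the gas may concentrate in a ball of velocities of any radius $c$. We measure $F$ by its $L^6$ averages over such balls, multiplied by $c^\theta$ with a small $\theta>0$. The extremal ball determines a collision time $\tau$. We call a particle \emph{young} if it has collided within the last $\Lambda\tau$ units of time, where $\Lambda$ is large, and \emph{old} otherwise.

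Young particles come from only $O(\log\Lambda)$ dyadic distances. They are therefore far from extremal at every point. Old particles may be extremal. However, a particle can complete at most one flight of duration $\Lambda\tau$ in a time interval of that length, whereas in an extremal concentration it would collide once in every time $\tau$. Concentrations of old particles are thus rare, by a factor close to $\Lambda$, and this compensates for the number of scales.

\subsubsection{Long distances.}
At distances larger than one, \eqref{crit} gives no smallness. There we use Serre's compensated integrability \cite{Serre}, which gains a power of $\sup F$.

\subsection{Organization of the paper}
Section \ref{s:basic} contains estimates for the gain term and the density. Section \ref{s:lower} bounds the collision frequency from below. Section \ref{s:tail} treats large velocities, and Section \ref{s:unif} proves the main a priori estimate. The theorems are proved in Section \ref{s:proof}, and the local theory is given in Appendix \ref{s:local}.

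Constants $C$ may depend on $p,A,M_0,\Omega$, but not on the time interval. Inside an integral in $s$, functions are evaluated at $(t-s,x-sv,v)$, as in \eqref{mild}.

\section{Basic inequalities}\label{s:basic}

\subsection{The gain term}
Fix $v\in\R^3$. For $f\ge0$, set
\[
G_f(\omega)=\int_0^\infty f(v+r\omega)\,r\,dr,\qquad \g(f)=\|G_f\|_{L^{3/2}(\Sp^2)} .
\]
The functional $\g$ depends on $v$, and it is monotone and countably subadditive. In polar coordinates, the Carleman representation is (see \cite[(4.1)]{Zhu})
\begin{equation}\label{carl}
Q_+(f,g)(v)=\frac1\pi\int_{\Sp^2}\int_{\Sp^2\cap\omega^\perp}G_f(\omega)\,G_g(\omega')\,d\omega'\,d\omega .
\end{equation}
We also put
\[
[f]_{w,c}=\Big(\fint_{B_c(w)}f^6\,du\Big)^{1/6},\qquad R_c=\{u:c/2<|u-v|\le c\}.
\]
Lebesgue estimates with the scaling of the next lemma are studied in \cite{HJKL}.

\begin{lemma}\label{gain}
Let $f,g\ge0$.
\begin{enumerate}
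\item[(i)] $Q_+(f,g)(v)\le C\,\g(f)\,\g(g)$.
\item[(ii)] $\g(f)\le C\|f\|_{L^\infty}^{1/3}\|f\|_{L^1}^{2/3}$, and $\g(f)^2\le C\|f\|_{L^\infty}L(f)(v)$.
\item[(iii)] Suppose $[f]_{v,c}\le a$. Let $m=\int_{R_c}f\,du$ and $z=m/(ac^3)$. Then $z\le C$, and
\[
\g(f\1_{R_c})^2\le C\,a\,c\,m\,z^{1/5}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The Funk transform $G\mapsto\int_{\Sp^2\cap\omega^\perp}G$ is bounded from $L^{3/2}(\Sp^2)$ to $L^3(\Sp^2)$ \cite{Christ}; this is also the functional form of Busemann's intersection inequality \cite{Bus}. Hence (i) follows from \eqref{carl} and H\"older's inequality.

For every $R>0$ we have $G_f(\omega)\le R^2\|f\|_{L^\infty}+R^{-1}\int f(v+r\omega)r^2\,dr$. Optimizing in $R$ gives
\[
G_f(\omega)^{3/2}\le C\|f\|_{L^\infty}^{1/2}\int_0^\infty f(v+r\omega)\,r^2\,dr ,
\]
and integration in $\omega$ proves the first bound in (ii). In the same way, $\|f\|_{L^1}\le CR^3\|f\|_{L^\infty}+L(f)(v)/R$ yields $\|f\|_{L^1}\le C\|f\|_{L^\infty}^{1/4}L(f)(v)^{3/4}$. This gives the second bound.

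In (iii), $z\le C$ by H\"older's inequality. Since $\int_{c/2}^c dr/r=\log2$, H\"older's inequality in $r$ gives $\g(f\1_{R_c})\le C\|f\1_{R_c}\|_{L^{3/2}}$. By interpolation between $L^1$ and $L^6$, this norm is at most $Cm^{3/5}(ac^{1/2})^{2/5}$. Squaring gives (iii).
\end{proof}

Choose $\eta\in(0,\frac12)$ so small that $4(q-2)^{-1}(1-\eta)^{-q/2-2}\le1-\eta$ for $q=p-1$ and $q=p$. This is possible because $p>7$. Still for fixed $v$, write
\[
f_<=f\1_{\{\jb u<\eta\jb v\}},\qquad f_>=f-f_< .
\]
The following lemma is the first half of \cite[Lemma 4.1]{Zhu}; a similar estimate appears in \cite[Section 8.3]{HJKLP}.

\begin{lemma}\label{slow}
Let $f,g\ge0$ and $q\in\{p-1,p\}$. Then $Q_+(f_<,g_<)(v)=0$, $\|f_<\|_{L^1}\le2L(f)(v)/\jb v$, and
\[
2\jb v^qQ_+(f_<,g)(v)\le(1-\eta)\|g\|_{\infty,q}\,L(f)(v).
\]
\end{lemma}

\begin{proof}
Suppose that $u=v+r\omega$ satisfies $\jb u<\eta\jb v$. Then $r\ge(1-\eta)\jb v$, which gives the $L^1$ bound. For $\omega'\perp\omega$ we have $|v\cdot\omega'|=|u\cdot\omega'|\le\eta\jb v$, so that
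\[
\jb{v+r'\omega'}^2\ge(1-\eta)\big(\jb v^2+r'^2\big).
\]
In particular $G_{g_<}(\omega')=0$. Moreover,
\[
G_g(\omega')\le\frac{\|g\|_{\infty,q}\jb v^{2-q}}{(q-2)(1-\eta)^{q/2}}\le\frac{\|g\|_{\infty,q}\jb v^{-q}\,r^2}{(q-2)(1-\eta)^{q/2+2}} .
\]
Insert this in \eqref{carl} and use $\iint f(v+r\omega)r^3\,dr\,d\omega=L(f)(v)$.
\end{proof}

In particular, at the velocity $v$,
\begin{equation}\label{split}
Q_+(f,f)=2Q_+(f_<,f_>)+Q_+(f_>,f_>).
\end{equation}

\subsection{Averages along characteristics}
Let $\rho=\int F\,dv$ and $E=\int\jb v^2F\,dv$. Condition \eqref{crit} gives, at every time,
\begin{equation}\label{mass}
\int_{B_r(x)}\rho\le\frac{Ar^2}{\log(e/r)}\quad(r\le1),\qquad\int_{B_r(x)}E\le C(r^2+r^3)\quad(r>0).
\end{equation}
We shall repeatedly use the two relations
\begin{equation}\label{ray}
\int_0^\infty\Sv\nu\,ds\le1,\qquad\fint_{B_c(w)}\Phi(t-s,x-sv)\,dv=\fint_{B_{cs}(x-sw)}\Phi(t-s,y)\,dy ,
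\end{equation}
where $\Phi\ge0$ is any function of time and position.

\subsection{Higher integrability of the density}
Serre's inequality \cite{Serre,Serre2} states the following. If $S$ is an integrable, compactly supported field of positive semidefinite symmetric $4\times4$ matrices on $\R^4$, and its row-wise divergence is a finite measure, then
\[
\int_{\R^4}(\det S)^{1/3}\le C\,\big(|\operatorname{Div}S|(\R^4)\big)^{4/3}.
\]
Serre also applied it to the moments of the Boltzmann equation, as we do here.

\begin{lemma}\label{serre}
Let $F\le N_0$ be a mild solution satisfying \eqref{data} and \eqref{crit}. For every time interval $J$ of length at most $1$,
\[
\int_J\int_{\T^3}\|Q_+(t,y,\cdot)\|_{L^\infty_v}\,dy\,dt\le CN_0^{8/9}.
\]
\end{lemma}

\begin{proof}
Let $\zeta\in C_c^\infty(\R^3)$ be nonnegative and equal to $1$ on a period cell, and set
\[
S=\1_J(t)\,\zeta(x)\int_{\R^3}(1,v)\otimes(1,v)\,F\,dv .
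\]
Since $p>7$, the local conservation laws and Green's formula hold for $F$. Thus $\operatorname{Div}S$ consists of a term containing $\nabla\zeta$, the traces at the two ends of $J$, and the flux of mass and momentum through $\partial\Omega$. The first two contributions are bounded by \eqref{mass}. The incoming flux is bounded by \eqref{data}. The outgoing flux of $\jb v^2F$ is then bounded by the global balance of mass and energy. Hence $\int(\det S)^{1/3}\le C$.

Where $\1_J\zeta=1$ and $\rho>0$, we have $\det S=\rho^4\det\Sigma$, with $\Sigma$ the covariance matrix of the probability density $F/\rho$. By Chebyshev's inequality, half of the mass lies in an ellipsoid of volume $C(\det\Sigma)^{1/2}$. Therefore $\rho\le CN_0(\det\Sigma)^{1/2}$, and so $\rho^2\le CN_0^{2/3}(\det S)^{1/3}$. It follows that $\int_J\int_{\T^3}\rho^2\le CN_0^{2/3}$. Interpolating with the total mass, we get $\int_J\int_{\T^3}\rho^{4/3}\le CN_0^{2/9}$. Finally, $Q_+\le CN_0^{2/3}\rho^{4/3}$ by Lemma \ref{gain}.
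\end{proof}

\section{Macroscopic lower bounds}\label{s:lower}

For $T<T^*$, put $N(T)=3+\sup_{t\le T}\|F(t)\|_{\infty,p}$. In this section constants may also depend on $\varphi$ and, when $\Omega=\T^3$, on the solution. They do not depend on $T$.

On the torus we use two known facts.
\begin{enumerate}
\item[(a)] A mild solution with positive mass, which is bounded and satisfies $\nu\le C\jb v$ on an initial time interval, has a Gaussian lower bound, uniform in $x$, at some time $t_0$ in that interval \cite[Section 3]{HJKLP}.
\item[(b)] For a global renormalized solution satisfying the energy and entropy inequalities, every sequence $t_n\to\infty$ has a subsequence along which $F(t_n+\cdot)$ converges in $L^1((0,1)\times\T^3\times\R^3)$ to a global Maxwellian \cite{Lions}.
\end{enumerate}

\begin{proposition}\label{lower}
Under the hypotheses of Theorem \ref{main}, there are $t_1\in(0,T^*)$ and $C$ such that, for all $T\in(t_1,T^*)$,
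\[
\nu(t,x,v)\ge C^{-1}e^{-C\sqrt{\log N(T)}}\,\jb v\qquad\text{on }[t_1,T]\times\Omega\times\R^3 .
\]
\end{proposition}

\begin{proof}
Write $N=N(T)$. It suffices to find, for each $(t,x)$, a subset of $B_C(0)$ of measure at least $C^{-1}$ on which $F(t,x,\cdot)\ge C^{-1}e^{-C\sqrt{\log N}}$.

\emph{Step 1.} Fix $c,R,T_2>0$ and a ball $B_c(w)\subset B_R(0)$. For $|v|\le R$ we have $\nu\le CN$ and $\nu\le C\sqrt{\rho E}$. By \eqref{mass}, the average of $\sqrt{\rho E}$ over a ball of radius $\ell$ is at most $C\ell^{-1}(\log(e/\ell))^{-1/2}$ if $\ell\le1$, and at most $C$ if $\ell\ge1$. Use the first bound on $\nu$ for $s\le1/N$, and the second with \eqref{ray} for $s\ge1/N$. This gives
\[
\fint_{B_c(w)}\int_0^{T_2}\nu\,ds\,dv\le C\sqrt{\log N},
\]
with $C$ depending on $c,R,T_2$. Hence, for three quarters of the velocities in $B_c(w)$,
\begin{equation}\label{surv}
\Sv(s)\ge e^{-C\sqrt{\log N}}\qquad\text{for all }s\le\min\{t_b,T_2\}.
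\end{equation}

\emph{Step 2.} Suppose $\partial\Omega\neq\emptyset$, and let $t_1$ be half the local existence time. The complement of $\Omega$ contains a ball. By periodicity, for each $x$ there is a ball of velocities, of fixed radius and contained in a fixed $B_R(0)$, on which $x-t_1v\notin\Omega$. For these velocities and $t\ge t_1$, the backward characteristic meets the boundary within time $t_1$. Thus $F\ge\varphi(v)\Sv(t_b)$, and \eqref{surv} with $T_2=t_1$ gives the claim.

\emph{Step 3.} Suppose $\Omega=\T^3$. Let $\phi=c_1\1_{B_1(0)}$ with $c_1>0$ small. By monotonicity of $Q_+$ and Lemma \ref{gain}, for $|v|\le\frac12$,
\[
Q_+(F,F)\ge Q_+(\phi,\phi)-2Q_+\big(\phi,(\phi-F)_+\big)\ge2c_2-C\|(\phi-F)_+\|_{L^1_v}^{2/3},
\]
where $c_2>0$ depends on $c_1$. Call a point $(t,y)$ \emph{emitting} if $Q_+(t,y,v)\ge c_2$ for all $|v|\le\frac12$.

By (a), and because $\nu\le C\jb v$ on a short time interval, we can choose $c_1$ and $\sigma>0$ so that almost every point of $[t_0,t_0+\sigma]\times\T^3$ is emitting and $t_1:=t_0+2\sigma<T^*$. If $T^*<\infty$, put $T_2=T^*$.

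If $T^*=\infty$, the Maxwellians in (b) have a fixed positive mass and bounded energy and entropy. After decreasing $c_1$, they are all larger than $\phi$. Consequently the measure of the non-emitting part of $[t-2,t-1]\times\T^3$ tends to zero as $t\to\infty$. In this case we take $T_2$ large.

For $t\le T_2$ let $I=[t-t_0-\sigma,t-t_0]$, and for $t>T_2$ let $I=[1,2]$. By \eqref{ray}, the point $(t-s,x-sv)$ is emitting for at least seven eighths of the pairs $(s,v)\in I\times B_{1/2}(0)$. So for three quarters of these velocities it is emitting for at least half of the times $s\in I$. Together with \eqref{surv} and \eqref{mild}, this gives $F\ge\frac12c_2|I|e^{-C\sqrt{\log N}}$ on half of $B_{1/2}(0)$.
\end{proof}

\section{Decay estimates for large velocities}\label{s:tail}

In this section and the next, $F$ is a mild solution on $[0,T]$ satisfying \eqref{data} and \eqref{crit}. We also assume that, for some $D\ge2$ and along every characteristic,
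\begin{equation}\label{range}
\Sv(s)\le3e^{-s\jb v/D}.
\end{equation}
In particular $\int_0^\infty\Sv\,ds\le3D/\jb v$. Constants do not depend on $D$ or $T$. We set
\[
N_0=3+\sup F,\qquad N=3+\sup\jb v^pF .
\]

\begin{proposition}\label{tail}
We have $N\le C(N_0D)^{4p}$.
\end{proposition}

\begin{proof}
Let $\delta\in(0,1)$ and $V_0\ge1$ be chosen below. For each $(t,x)$, let $X=X(t,x)$ be the set of velocities $v$ such that
\[
\jb v\ge V_0\qquad\text{and}\qquad\int_0^\infty\Sv\,L(F_>)\,ds>\delta .
\]
Here $F_>$ is taken relative to the velocity $v$ of the characteristic.

\emph{Step 1. The set $X$ is sparse.} We claim that, for every ball and every $V\ge1$,
\begin{equation}\label{sparse}
\big|X\cap B_c(w)\cap\{\jb v\ge V\}\big|\le\kappa\Big(\frac{c^2}V+\frac{c^3}{V^2}\Big),\qquad\kappa=C_\delta D\log N .
\end{equation}
Indeed, $L(F_>)(v)\le CE/\jb v\le CN$. So the times $s\le s_1:=\delta/(2CN)$ contribute at most $\delta/2$ to the integral defining $X$. By Chebyshev's inequality, \eqref{range}, \eqref{ray} and \eqref{mass}, the left side of \eqref{sparse} is at most
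\[
\frac{C}{\delta V}\int_{s_1}^\infty e^{-sV/D}\Big(\frac{c^2}s+c^3\Big)ds\le\frac C{\delta V}\Big(c^2\log\Big(e+\frac D{s_1}\Big)+\frac{c^3D}V\Big).
\]
This proves \eqref{sparse}. We may assume $\kappa\ge1/\eta$. The number $\kappa$ does not depend on $V_0$, and we now set
\[
V_0=\delta^{-3}N_0\kappa^2D .
\]
In Steps 2 and 3, constants depend only on $p$.

\emph{Step 2. Gain produced by the sparse set.} Write $F=F^g+F^b$ with $F^b=F\1_X$, and let $N_g=\sup\jb v^pF^g$. Fix $v$ with $V=\jb v\ge V_0$, and put $H=NV^{-p}$. At any point $(t,x)$,
\[
k:=\|F^b_>\|_{L^\infty}\le\min\{CH,N_0\},\qquad\|F^b_>\|_{L^1}\le CH\kappa V .
\]
For the second bound, note that by \eqref{sparse} the part of $X$ in a shell $\{V'\le\jb u<2V'\}$ has measure at most $C\kappa V'$, and sum over $V'=2^j\eta V$, $j\ge0$. By Lemma \ref{slow}, $\|F_<\|_{L^1}\le2\nu/V$. Lemma \ref{gain} and Young's inequality now give
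\begin{equation}\label{sb}
\begin{aligned}
2Q_+(F_<,F^b_>)&\le CN_0^{1/3}(\nu/V)^{2/3}\,H(\kappa V)^{2/3}\\
&\le CH\big(\delta\nu+\delta^{-2}N_0\kappa^2\big).
\end{aligned}
\end{equation}

Next let $\beta=\kappa/V\le\delta^3$, and suppose $k>0$. For $c\ge1$, we apply \eqref{sparse} on $B_c(v)$ and obtain $\|F^b_>\|_{L^1}\le C\beta kc^3+\nu/c$. The choice $c^4=1+\nu/(\beta k)$ gives
\[
\|F^b_>\|_{L^1}\le C(\beta k)^{1/4}(\nu+\beta k)^{3/4}.
\]
By Lemma \ref{gain}(ii),
\begin{equation}\label{bb}
\g(F^b_>)^2\le Ck\beta^{1/3}(\nu+\beta k)\le C\delta H(\nu+N_0).
\end{equation}
This is trivially true if $k=0$.

\emph{Step 3. Conclusion.} We insert \eqref{split} in \eqref{mild}, and use $\int\Sv\nu\,ds\le1$ and $\int\Sv\,ds\le3D/V_0$. By Lemma \ref{slow}, \eqref{sb} and the choice of $V_0$, the term $2Q_+(F_<,F_>)$ contributes at most $(1-\eta)N_g+C\delta N$ to $V^pF$.

For the other term, Lemma \ref{gain} and \eqref{bb} give two bounds:
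\[
V^pQ_+(F_>,F_>)\le CN\,L(F_>),\qquad V^pQ_+(F_>,F_>)\le CN_g\nu+C\delta N(\nu+N_0).
\]
We use the first one when $v\notin X$ and the second one in general. For $\jb v<V_0$ we simply have $\jb v^pF\le N_0V_0^p$. With $Z=3+M_0+N_0V_0^p$, we obtain
\[
N_g\le Z+(1-\eta)N_g+C\delta N,\qquad N\le Z+CN_g+C\delta N .
\]
Both $N_g$ and $N$ are finite. Choosing $\delta$ small in terms of $p$, we conclude that $N\le CZ$. Thus $N\le CN_0^{p+1}D^{3p}(\log N)^{2p}$. Since $(\log N)^{2p}\le CN^{1/4}$, the proposition follows.
\end{proof}

\section{Uniform $L^\infty$ estimate}\label{s:unif}

We keep the hypotheses of Section \ref{s:tail}. The goal is the following estimate.

\begin{proposition}\label{unif}
We have $N\le CD^C$.
\end{proposition}

\subsection{The control norm}
Let $\theta=1/(1000p)$, and define
\[
\M=\max\Big\{1,\ \sup_{t,x,w,c}c^\theta[F(t,x,\cdot)]_{w,c}\Big\},\qquad a(c)=\M c^{-\theta},\qquad\tau(c)=\frac1{a(c)c^4}.
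\]
Since $[F]_{w,c}\le CN\min\{1,c^{-1/2}\}$, the number $\M$ is finite. One may think of $\tau(c)$ as the collision time of a gas that fills a ball of velocities of radius $c$ with height $a(c)$. Put $\nu_c=\frac c2\int_{R_c}F\,du$. By Lemma \ref{gain}(iii),
\begin{equation}\label{dyad}
\nu_c\le\min\{\nu,\ C/\tau(c),\ c\rho\},\qquad\g(F\1_{R_c})^2\le Ca(c)\nu_c .
\end{equation}
Summing two geometric series over dyadic rings, we find for every $c>0$
\begin{equation}\label{inout}
\g\big(F\1_{\{|u-v|>c\}}\big)^2\le Ca(c)\nu,\qquad\g\big(F\1_{\{|u-v|\le c\}}\big)^2\le Ca(c)/\tau(c).
\end{equation}
Choose $c$ with $\tau(c)=D$. Then $Q_+\le Ca(c)(\nu+1/D)$, and \eqref{mild} gives
\begin{equation}\label{N0}
N_0\le C\M(\M D)^{\theta/3}.
\end{equation}

By \eqref{N0} and Proposition \ref{tail}, it suffices to prove that $\M\le\max\{C,D^{2/\theta}\}$. From now on we assume that
\[
D\le\M^{\theta/2}\quad\text{and that }\M\text{ is sufficiently large},
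\]
and we seek a contradiction. We write $o(1)$ for quantities that tend to zero as $\M\to\infty$, uniformly in all points and balls. Under this assumption,
\begin{equation}\label{poly}
N_0\le\M^{1+\theta},\qquad N\le\M^{5p}.
\end{equation}

Fix a radius $c_0$. We shall prove that, at every point and for every center $w$,
\begin{equation}\label{goal}
[F]_{w,c_0}\le o(1)\,a(c_0).
\end{equation}
This contradicts the definition of $\M$. If $c_0\ge\M^{12p}$, then $c_0^\theta[F]_{w,c_0}\le CNc_0^{\theta-1/2}\le C$, and \eqref{goal} holds. We may therefore assume $c_0\le\M^{12p}$.

Set
\[
\Gamma=\log\M,\qquad K=\Gamma^{1/4},\qquad\Lambda=e^{\sqrt\Gamma},\qquad s_*=\Lambda\tau(c_0),\qquad s_\infty=\M^\theta .
\]
At every point $(t,x,v)$, we split $F$ into its old and young parts:
\[
F^o=\int_{[s_*,s_\infty]}\Sv\,Q_+\,ds,\qquad F^y=F-F^o .
\]
If $s_*>s_\infty$, then $F^o=0$. We have $Q_+\le CN^2$ and $s_\infty/D\ge\M^{\theta/2}$. By \eqref{range} and \eqref{poly}, the times $s>s_\infty$ contribute at most $1$ to \eqref{mild}. Hence
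\begin{equation}\label{Fy}
0\le F^y\le M_0+1+\int_0^{\min\{s_*,s_\infty\}}\Sv\,Q_+\,ds .
\end{equation}

In the next lemma and below, sums over $c'\le Kc$ run over the radii $c'=2^{-j}Kc$, $j\ge0$.

\begin{lemma}\label{sum}
Fix a point $(t,x)$, a ball $B_c(w)$ and an interval $I\subset[0,\infty)$. Suppose that $\g(F\1_{R_{c'}})^2\le Ca(c')\mu_{c'}$ for all $c'\le Kc$, with some functions $\mu_{c'}\ge0$. Then
\begin{equation}\label{sum1}
\Big[\int_I\Sv Q_+\,ds\Big]_{w,c}\le Ca(c)\bigg\{K^{-\theta}+\bigg(\sum_{c'\le Kc}\Big(\frac c{c'}\Big)^{\theta/2}\Big[\int_I\Sv\mu_{c'}\,ds\Big]_{w,c}^{1/2}\bigg)^2\bigg\}.
\end{equation}
Moreover, if $0\le\tilde\nu\le\nu_{c'}$, then
\begin{equation}\label{sum2}
\Big[\int_I\Sv\tilde\nu\,ds\Big]_{w,c}^6\le\fint_{B_c(w)}\int_I\Sv\tilde\nu\,ds\,dv\le1 .
\end{equation}
If also $cs_2\le1$, then
\begin{equation}\label{sum3}
\fint_{B_c(w)}\int_{s_1}^{s_2}\tilde\nu\,ds\,dv\le C\,\frac{c'}c\int_{cs_1}^{cs_2}\frac{d\ell}{\ell\log(e/\ell)} .
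\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{gain}(i) and \eqref{inout},
\[
Q_+\le Ca(Kc)\nu+C\Big(\sum_{c'\le Kc}\big(a(c')\mu_{c'}\big)^{1/2}\Big)^2 .
\]
The first term contributes at most $Ca(c)K^{-\theta}$. For the second, apply Minkowski's inequality in $L^2(\Sv\,ds)$ and then in $L^{12}(B_c(w))$. This proves \eqref{sum1}. Inequality \eqref{sum2} holds because $\int\Sv\tilde\nu\,ds\le1$ for each $v$. Finally, \eqref{sum3} follows from $\tilde\nu\le c'\rho$, \eqref{ray} and \eqref{mass}.
\end{proof}

\subsection{Young particles}

\begin{lemma}\label{young}
There is $C\ge1$ such that, with $\lambda=C\Gamma^{-\theta/4}$,
\[
[F^y(t,x,\cdot)]_{w,c}\le\lambda\,a(c)\qquad\text{for all }t,x,w\text{ and all }c\le Kc_0 .
\]
\end{lemma}

\begin{proof}
Since $c\le K\M^{12p}$, we have $a(c)\ge\M^{1/2}$, so the constant in \eqref{Fy} is negligible. Let $s_2=\min\{s_*,s_\infty\}$ and $\alpha=1/(4-\theta)$. As $s_*^\alpha=(\Lambda/\M)^\alpha/c_0$,
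\begin{equation}\label{short}
cs_2\le Kc_0\,s_*^\alpha s_\infty^{1-\alpha}\le K(\Lambda/\M)^\alpha\M^\theta\le\M^{-1/5}.
\end{equation}
Let $c'\le Kc$ and $s_1=\Gamma^{-2}\tau(c)$. By \eqref{dyad},
\[
\int_0^{s_1}\nu_{c'}\,ds\le C\Gamma^{-2}(c'/c)^{4-\theta}\le C\Gamma^{-2}K^3\,c'/c .
\]
If $s_1<s_2$, we apply \eqref{sum3} on $[s_1,s_2]$. There $\log(e/\ell)\ge\Gamma/5$ by \eqref{short}, while
\[
\log(s_2/s_1)\le\log(\Lambda K^4\Gamma^2)\le C\Gamma^{1/2}.
\]
In all cases,
\[
\fint_{B_c(w)}\int_0^{s_2}\nu_{c'}\,ds\,dv\le C\Gamma^{-1/2}\,c'/c .
\]
We use \eqref{sum1} with $\mu_{c'}=\nu_{c'}$. By \eqref{sum2}, the sum in \eqref{sum1} is at most
\[
C\Gamma^{-1/24}\sum_{c'\le Kc}(c'/c)^{1/12-\theta/2}\le C\Gamma^{-1/24}K^{1/12}=C\Gamma^{-1/48}.
\]
Since $K^{-\theta}=\Gamma^{-\theta/4}$, the lemma follows.
\end{proof}

From now on $\M$ is so large that $\lambda\le1$.

\subsection{Old particles}
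The first lemma counts the collisions that end a long flight.

\begin{lemma}\label{count}
Fix $(t,x)$ and $w$, and let $\Phi=\int_{B_{2Kc_0}(w)}F^o\nu\,du$, a function of time and position. If $s_*\le\sigma\le1/c_0$, then
\[
\fint_{B_{c_0}(w)}\int_\sigma^{2\sigma}\Phi(t-s,x-sv)\,ds\,dv\le\frac{CK^3}{c_0s_*}.
\]
\end{lemma}

\begin{proof}
Consider a time interval $[t',t'+s_*]$ and a characteristic $Y(t'')=y+(t''-t')u$. An old particle present at time $t''$ in this interval has neither collided nor entered $\Omega$ since time $t'$. In formulas, \eqref{mild} and the definition of $F^o$ give
\[
F^o(t'',Y(t''),u)\le F(t',y,u)\exp\Big(-\int_{t'}^{t''}\nu(\xi,Y(\xi),u)\,d\xi\Big).
\]
If $t'<0$ or $y\notin\Omega$, both sides vanish. Consequently,
\begin{equation}\label{once}
\int_{t'}^{t'+s_*}(F^o\nu)(t'',Y(t''),u)\,dt''\le F(t',y,u).
\end{equation}

By \eqref{ray}, the quantity to be estimated is at most
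\[
\frac C{(c_0\sigma)^3}\int_\sigma^{2\sigma}\int_{B_{2c_0\sigma}(x-sw)}\int_{B_{2Kc_0}(w)}(F^o\nu)(t-s,y',u)\,du\,dy'\,ds .
\]
Cover the time range by at most $2\sigma/s_*$ intervals $[t',t'+s_*]$. For each of them, a characteristic that meets the region of integration has
\[
|y-(x-(t-t')w)|\le2c_0\sigma+2Kc_0s_*\le4Kc_0\sigma .
\]
By \eqref{once}, each interval contributes at most the mass of a ball of radius $4Kc_0\sigma$ at time $t'$. By \eqref{mass}, this mass is at most $CK^3(c_0\sigma)^2$. Summing over the intervals proves the lemma.
\end{proof}

The second lemma shows that old particles produce a significant gain only where they collide quickly.

\begin{lemma}\label{sat}
For $c'\le Kc_0$ there is a function $0\le\nu^o_{c'}\le\nu_{c'}$ of $(t,x,v)$ such that
\[
\g(F\1_{R_{c'}})^2\le Ca(c')\big(\lambda\nu_{c'}+\nu_{c'}^o\big),\qquad\nu^o_{c'}\le C\lambda^{-7}c'\tau(c')\int_{R_{c'}}F^o\nu\,du .
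\]
\end{lemma}

\begin{proof}
Let $m=\int_{R_{c'}}F^o\,du$ and $z=m/(a(c')c'^3)$, and define $\nu^o_{c'}=\frac12c'm\,\1_{\{z\ge\lambda^5\}}$. By Lemmas \ref{gain}(iii) and \ref{young},
\[
\g(F^y\1_{R_{c'}})^2\le C\lambda a(c')\nu_{c'},\qquad\g(F^o\1_{R_{c'}})^2\le Ca(c')c'm\,z^{1/5}.
\]
Since $z\le C$, the first inequality of the lemma follows.

For the second, suppose $z\ge\lambda^5$. Every ball of velocities of radius $r$ carries mass at most $C_1\M r^{3-\theta}$. This equals $m/2$ for $r=c'(z/2C_1)^{1/(3-\theta)}$. Hence, for every $u$,
\[
\nu(u)\ge\frac{rm}2\ge\frac{z^{1+1/(3-\theta)}}{C\tau(c')}\ge\frac{\lambda^7}{C\tau(c')} .
\]
Multiply by $F^o(u)$ and integrate over $R_{c'}$.
\end{proof}

\subsection{Proof of Proposition \ref{unif}}
By Lemma \ref{young}, it remains to prove \eqref{goal} for $F^o$. We may assume $s_*\le s_\infty$, and then $s_*<1/c_0$ by \eqref{short}. Split $[s_*,s_\infty]$ into
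\[
I_1=[s_*,\min\{s_\infty,1/c_0\}],\qquad I_2=(1/c_0,s_\infty],
\]
where $I_2$ may be empty.

\emph{Step 1. The interval $I_1$.} We have $c_0s_*\ge c_0\tau(c_0)\ge\M^{-37p}$. So $I_1$ is covered by at most $C\Gamma$ intervals $[\sigma,2\sigma]$ with $s_*\le\sigma\le1/c_0$. Also, the integral on the right side of \eqref{sum3}, taken over $c_0I_1$, is at most $C\log\Gamma$. For $c'\le Kc_0$, define
\[
P_{c'}=\fint_{B_{c_0}(w)}\int_{I_1}\Sv\nu_{c'}\,ds\,dv,\qquad P^o_{c'}=\fint_{B_{c_0}(w)}\int_{I_1}\Sv\nu^o_{c'}\,ds\,dv .
\]
By \eqref{sum2} and \eqref{sum3},
\begin{equation}\label{P1}
P^o_{c'}\le P_{c'}\le\min\{1,\ C(\log\Gamma)\,c'/c_0\}.
\end{equation}
For $v\in B_{c_0}(w)$ the ring $R_{c'}$ lies in $B_{2Kc_0}(w)$. Lemmas \ref{sat} and \ref{count} therefore give a second bound:
\begin{equation}\label{P2}
P^o_{c'}\le C\Gamma\lambda^{-7}K^3\,\frac{c'\tau(c')}{c_0s_*}\le\frac{C\Gamma^3}\Lambda\Big(\frac{c_0}{c'}\Big)^{3-\theta}.
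\end{equation}
Taking the geometric mean of \eqref{P1} and \eqref{P2} with weights $\frac78$ and $\frac18$, we get
\[
P^o_{c'}\le C\Gamma\Lambda^{-1/8}(c'/c_0)^{1/2+\theta/8}.
\]

Now apply \eqref{sum1} with $c=c_0$ and $\mu_{c'}=\lambda\nu_{c'}+\nu^o_{c'}$. By \eqref{sum2}, the sum in \eqref{sum1} is at most
\[
\sum_{c'\le Kc_0}\Big(\frac{c_0}{c'}\Big)^{\theta/2}\Big(\lambda^{1/2}P_{c'}^{1/12}+(P^o_{c'})^{1/12}\Big)\le C\lambda^{1/2}(\log\Gamma)^{1/12}+CK\Gamma\Lambda^{-1/96}.
\]
Here we used $P_{c'}\le1$ for $c'>c_0$, and $\theta/2<1/24$ for the sums over $c'\le c_0$. Since $\lambda=C\Gamma^{-\theta/4}$ and $\Lambda=e^{\sqrt\Gamma}$, the right side is $o(1)$. Thus
\[
\Big[\int_{I_1}\Sv Q_+\,ds\Big]_{w,c_0}\le o(1)\,a(c_0).
\]

\emph{Step 2. The interval $I_2$.} Let $W(v)=\int_{I_2}\Sv Q_+\,ds$, so that $W\le F\le N_0$. For $s\in I_2$, the spatial ball in \eqref{ray} has radius at least $1$. The average of a nonnegative periodic function over such a ball is at most $C$ times its integral over $\T^3$. By Lemma \ref{serre},
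\[
\fint_{B_{c_0}(w)}W\,dv\le Cs_\infty N_0^{8/9}.
\]
Using \eqref{poly}, we obtain
\[
[W]_{w,c_0}\le N_0^{5/6}\big(Cs_\infty N_0^{8/9}\big)^{1/6}\le C\M^{53/54+2\theta}\le C\M^{0.982}.
\]
On the other hand, $a(c_0)\ge\M^{1-12p\theta}=\M^{0.988}$. Hence $[W]_{w,c_0}\le o(1)a(c_0)$.

This proves \eqref{goal} for every $c_0$, which is the desired contradiction. \qed

\section{Proof of Main Theorems}\label{s:proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t_1$ be given by Proposition \ref{lower}, and let $t_1<T<T^*$. On $[t_1,T]$, the function $F$ is a mild solution with initial datum $F(t_1)$. It satisfies \eqref{data} with $M_0+N(t_1)$ in place of $M_0$, and it satisfies \eqref{range} with $D=C\exp(C\sqrt{\log N(T)})$. Proposition \ref{unif} gives
\[
N(T)\le N(t_1)+C\exp\big(C\sqrt{\log N(T)}\big),
\]
with $C$ independent of $T$. The right side is sublinear in $N(T)$, so $N(T)$ is bounded for $T<T^*$. By Proposition \ref{local}, $T^*=\infty$.

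Next let $\Omega$ be bounded, drop nondegeneracy, and suppose $T^*<\infty$. Whenever $\Sv(s)\neq0$ we have $s\jb v\le T^*+\operatorname{diam}\Omega$. So \eqref{range} holds with $D=2+T^*+\operatorname{diam}\Omega$. Proposition \ref{unif} then bounds $N(T)$ for $T<T^*$, which is a contradiction.

For the last assertion we use \cite[Corollary 1.15]{HJKLP}. It provides $\beta_*$ with the following property. If $p\ge\beta_*$, and a global mild solution on the unit torus has the mass, momentum and energy of $\mu$ and satisfies $\sup_{t,x,v}\jb v^pF<\infty$, then it is the unique global dissipative mild solution with its datum, and \eqref{decay} holds. We have just verified the required bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $r\le1$. On the set where $\jb v^4F\ge r^{-1/2}$,
\[
\log\frac er\le1+2\log_+F+8\log\jb v\le C\big(\jb v^2+\log_+F\big).
\]
The rest of $B_r(x)\times\R^3$ carries mass at most $Cr^{5/2}$, and $r^{1/2}\log(e/r)\le C$. Thus \eqref{morrey} implies \eqref{crit}. Finally, $\int_{B_r}h\le Cr^2\|h\|_{L^{3,\infty}}$.
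\end{proof}

\subsection{Proof of Theorem \ref{sym}}
By uniqueness, the maximal solution has the symmetries of the data. In cases (i)--(iii), the function $h(t,\cdot)$ is therefore constant on each leaf $\Sigma$ of a foliation of $\Omega$ by spheres, cylinders or planes. Since $R_1>0$, we have $|\Sigma\cap B_r(x)|\le Cr^2|\Sigma|$ uniformly in the leaf. Integrating over the leaves,
\[
\int_{B_r(x)}h(t,y)\,dy\le Cr^2\int_\Omega h(t,y)\,dy .
\]
From the elementary inequality $F\log_-F\le\frac14|v|^2F+Ce^{-|v|^2/8}$ we get $\int_\Omega h\le C+C\iint\Psi(F)$. By \eqref{H} and \eqref{data}, this is at most $C(1+t)$.

If $T^*$ were finite, \eqref{morrey} would hold, and Corollary \ref{cor} would give $T^*=\infty$. In case (i) the domain is bounded, so nondegeneracy is not needed. If $\Fin=\mu$, the data are nondegenerate and the boundary term in \eqref{H} vanishes. Then \eqref{morrey} holds on $[0,\infty)$, and the solution is uniformly bounded.

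Finally, let $\Omega$ be a ball, and suppose that $\int_{|y|<r}h\le A'r^2$ for all $r>0$ and $t<T^*$. If $|x|\le2r$, then $B_r(x)\subset B_{3r}(0)$. If $|x|>2r$, then $B_r(x)$ lies in $B_{2|x|}(0)$ and covers a fraction at most $Cr^2/|x|^2$ of each sphere centered at the origin. In both cases $\int_{B_r(x)}h\le CA'r^2$. Hence \eqref{morrey} holds and $T^*=\infty$. \qed

\appendix

\section{Local theory}\label{s:local}

\begin{proposition}\label{local}
Let $p>7$ and assume \eqref{data} with $M_0\ge1$. There is a mild solution on $[0,c_p/M_0]$, where $c_p>0$ depends only on $p$. Mild solutions are unique on every time interval. Consequently there is a maximal solution on some interval $[0,T^*)$, and $\|F(t)\|_{\infty,p}$ is unbounded if $T^*<\infty$.
\end{proposition}

\begin{proof}
Constants in this proof depend only on $p$. By Lemma \ref{gain}(ii), $\g(f_>)\le C\|f\|_{\infty,q}\jb v^{2-q}$ for $q\in\{p-1,p\}$. With \eqref{split} and Lemma \ref{slow}, this gives for $f\ge0$
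\begin{equation}\label{A1}
\jb v^pQ_+(f,f)\le\|f\|_{\infty,p}\big((1-\eta)L(f)+C\|f\|_{\infty,p}\big).
\end{equation}
For $f,g\ge0$ and $d=f-g$, we have
\[
Q_+(f,f)-Q_+(g,g)=2Q_+(f_<,d_>)+2Q_+(d_<,g_>)+Q_+(f_>+g_>,d_>).
\]
Apply Lemma \ref{slow} with $q=p-1$ to the first term and with $q=p$ to the second, and Lemma \ref{gain} to the third. Since $L(|d|)\le C\jb v\|d\|_{\infty,p-1}$, we obtain
\begin{equation}\label{A2}
\begin{aligned}
&\jb v^{p-1}\Big(|Q_+(f,f)-Q_+(g,g)|+(f+g)L(|d|)\Big)\\
&\qquad\le\|d\|_{\infty,p-1}\Big((1-\eta)L(f)+C\|f\|_{\infty,p}+C\|g\|_{\infty,p}\Big).
\end{aligned}
\end{equation}

Let $F^0=0$. Define $F^{j+1}\ge0$ at every point by \eqref{mild}, with $L(F^j)$ and $Q_+(F^j,F^j)$ in place of $\nu$ and $Q_+$. By \eqref{A1}, the norms $N_j=\sup_{t\le T}\|F^j(t)\|_{\infty,p}$ satisfy
\[
N_{j+1}\le M_0+(1-\eta)N_j+CTN_j^2 .
\]
Hence $N_j\le2M_0/\eta$ for $T=c_p/M_0$ with $c_p$ small.

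The difference $d^{j+1}=F^{j+1}-F^j$ has zero data for $j\ge1$. Along characteristics it solves
\[
\big(\partial_t+v\cdot\nabla_x+L(F^j)\big)d^{j+1}=Q_+(F^j,F^j)-Q_+(F^{j-1},F^{j-1})-F^jL(d^j).
\]
By \eqref{A2},
\[
\sup_{t\le T}\|d^{j+1}\|_{\infty,p-1}\le(1-\eta+CTM_0)\sup_{t\le T}\|d^j\|_{\infty,p-1}.
\]
For $c_p$ small, the sequence converges uniformly. By dominated convergence its limit is a mild solution.

The same estimate, applied to the difference of two mild solutions on successive short intervals, proves uniqueness. If $\|F(t)\|_{\infty,p}$ stayed bounded as $t\uparrow T^*<\infty$, we could restart close to $T^*$ and continue the solution beyond it.
\end{proof}

\end{document}
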